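\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\sB}{\mathsf B}
\newcommand{\sT}{\mathsf T}
\newcommand{\sw}{\mathsf w}
\newcommand{\rd}{\mathrm d}
\newcommand{\ri}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
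\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\title{Relaxation in logarithmic time for two-dimensional\\ Dyson Brownian motion for general $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ Brownian particles with logarithmic repulsion on the two-dimensional torus, at any fixed inverse temperature $\beta>0$. We prove that from every initial configuration the system equilibrates in time $O(\log N)$, and that this order is optimal. At all later times a local law and rigidity estimates hold down to the interparticle distance, with no logarithmic loss, and the relative entropy with respect to the Coulomb gas is $o(N)$. Linear statistics converge to the equilibrium Gaussian free field on the macroscopic scale and, around most points, on every mesoscopic scale.
\end{abstract}

\section{Introduction}

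Dyson \cite{Dy} proposed to study the log-gas through a diffusion that leaves it invariant, and he predicted how long this diffusion needs to equilibrate on different length scales. For particles on a line his predictions have been confirmed in great generality. Relaxation of the local statistics was proved in \cite{ESY,LSY}. For general $\beta$ and general potentials, Huang and Landon \cite{HL} obtained a local law, rigidity and a mesoscopic central limit theorem by a purely dynamical argument, and the theory has since reached the spectral edge \cite{AH,HZ}. It rests on two facts: the energy is convex once the particles are ordered, and the Stieltjes transform satisfies a closed equation.

Both facts fail in two dimensions, which is the subject of this paper. Let $\bT=\bC/L\bZ^2$ with $L^2=\pi N$, and let $g$ be the mean zero solution of $-\Delta g=2\pi(\delta_0-L^{-2})$. Thus $g(x)+\log|x|$ is smooth near the origin. For $\beta>0$ we consider
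\begin{equation}\label{DBM}
\rd x_i=\sqrt{\frac2\beta}\,\rd W_i+b_i\,\rd t,\qquad b_i=-\sum_{j\ne i}\nabla g(x_i-x_j),\qquad i=1,\dots,N,
\end{equation}
where the $W_i$ are independent planar Brownian motions and the initial positions are distinct. Dividing lengths by $\sqrt N$, with no change of time, gives the normalization of \cite{HL}. The invariant measure is the two-dimensional Coulomb gas, or one-component plasma,
\[
\rd\Pi\propto e^{-\beta H}\rd x_1\cdots\rd x_N,\qquad H=\sum_{i<j}g(x_i-x_j).
\]
For $\beta=2$ this is the periodic counterpart of the Ginibre ensemble. Dyson's question has three parts here. Starting from an arbitrary configuration, how long does it take until the following hold?
\begin{enumerate}
\item On the \emph{macroscopic} scale $L$, smooth linear statistics have fluctuations of order one, given by the Gaussian free field.
\item The same is true on the \emph{mesoscopic} scales $1\ll r\ll L$, and a local law holds on all of them.
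\item On the \emph{microscopic} scale $1$, the particles are arranged as under $\Pi$.
\end{enumerate}

Much is known about $\Pi$ itself and its analogues in the plane. Local laws were proved in \cite{BBNY1,Le}, and down to the microscopic scale by Armstrong and Serfaty \cite{AS}. The central limit theorem is due to \cite{RV,AHM} for $\beta=2$ and to \cite{LS2,BBNY2} for all $\beta$. Microscopic arrangements obey a large deviation principle at speed $N$ \cite{LS1}.

Less is known about the dynamics. Bolley, Chafa\"i and Fontbona \cite{BCF} proved well-posedness in the plane and a Poincar\'e inequality for each $N$, and asked how the speed of convergence depends on $N$. The modulated energy method \cite{Se,BJW,RS} gives the mean-field limit when the initial data approximate a regular density. For the long time behavior of the limiting equation and its particle approximations, see \cite{CCCF,LG}. Rosenzweig \cite{Ro} proved a uniform logarithmic Sobolev inequality in the high temperature regime $\beta\asymp1/N$. For the Ginibre ensemble, $\beta=2$, Chafa\"i \cite{Ch} and Suzuki \cite{Su} found a spectral gap independent of $N$. A gap bounds the relaxation time by the logarithm of the initial $\chi^2$ distance, and that logarithm can be of order $N$ or larger.

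We show that for every $\beta>0$ the answer is $O(\log N)$, with no assumption on the initial data. Theorem \ref{t:local} is a local law on all scales down to the microscopic one. Corollary \ref{c:rigid} is the resulting rigidity estimate. In macroscopic units it bounds the Stieltjes transform on scale $\eta$ with error $1/(N\eta)$, as in \cite{HL}. Theorem \ref{t:entropy} states that the entropy relative to $\Pi$ is $o(N)$. Theorem \ref{t:clt} is the central limit theorem with the equilibrium variance. All of these hold for every $t\ge C\log N$, and Remark \ref{r:sharp} shows that a time of this order is needed. No hypothesis on phase transitions is made, so the results include the low temperatures at which the gas is expected to freeze.

The main obstacle is that $H$ has critical points far from equilibrium. If the particles are equally spaced on a horizontal circle of $\bT$, every force vanishes although the energy is of order $N^2$. So the energy is not controlled by its dissipation $\sum|b_i|^2$. We enlarge the dissipation by $\sum\rho_i^{-2}$, where $\rho_i$ is the distance from $x_i$ to its nearest neighbor. By comparing the first three powers of the Stieltjes transform, we show that the enlarged quantity does control the energy (Proposition \ref{p:PL}). We then show that the noise produces the missing term, by adding a bounded correction per particle to the energy (Lemma \ref{l:Phi}). Both statements are local, and an induction from large to small scales gives the local law. For the other two theorems we compare the configuration with modifications of it inside a large ellipse.

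Several ingredients are borrowed. Lemma \ref{l:linear} is the stress tensor computation of the modulated energy method \cite{Se,RS}. Local energies for gradient dynamics go back to Fritz \cite{Fr}, and induction on scales is used at equilibrium in \cite{BBNY1,Le,AS}. Squaring the Stieltjes transform is standard for critical measures \cite{MR}, and Lemma \ref{l:eps} uses the nondegeneracy argument for obstacle problems \cite{CS}. Section \ref{s:entropy} follows Holley's route from entropy production to the Gibbs property \cite{Ho}, and then a variational principle; for the one-dimensional log-gas such a principle is proved in \cite{CL}. The term estimated in Section \ref{s:clt} is the anisotropy of \cite{LS2,BBNY2}.

We do not treat external potentials or a gas with an edge. Theorem \ref{t:entropy} concerns the entropy per particle and does not assert convergence in total variation.

Section \ref{s:back} contains preliminary estimates. The local law is proved in Section \ref{s:local}, the entropy bound in Section \ref{s:entropy}, and the central limit theorem in Section \ref{s:clt}.

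Constants $c,C$, and those implicit in $\ls$, $\asymp$ and $O(\cdot)$, depend only on $\beta$ and on fixed cutoff or test functions, unless a subscript indicates otherwise. They never depend on $N$ or on the initial data, and $N$ is assumed large. For a random variable, $\|\cdot\|_p$ is the $L^p(\bP)$ norm. We write $B(z,r)$ for a disc, $B_r=B(0,r)$, and $x_{ij}=x_i-x_j$. Vectors are identified with complex numbers, and configurations are lifted periodically to $\bC$ when convenient.

\section{Background on the two-dimensional dynamics}\label{s:back}

The generator of \eqref{DBM} is $\cL=\beta^{-1}\Delta+b\cdot\nabla$, acting in all $2N$ variables, and
\begin{equation}\label{e:LH}
\cL H=-\sum_i|b_i|^2+\frac2\beta(N-1).
\end{equation}
Since $H$ is bounded below and tends to infinity at collisions, there is a unique global strong solution and particles never meet, as in \cite{BCF}. The process is reversible for $\Pi$.

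Set
\[
\mu=\sum_i\delta_{x_i},\qquad\nu=\mu-\frac{\rd x}\pi,\qquad X(f)=\int f\,\rd\nu,\qquad F=-\nabla g*\mu .
\]
Then $\dv F=2\pi\nu$. The conjugate $m=\bar F$ is the periodic Stieltjes transform: $m(z)+\bar z$ is meromorphic on $\bC$, with simple poles of residue one at the particles. A subscript $t$ denotes evaluation at time $t$.

Fix a smooth radial probability density $\varphi$ supported in $B_{1/2}$. Let $\kappa=\varphi*\varphi$, $\varphi_r=r^{-2}\varphi(\cdot/r)$, $\kappa_r=\varphi_r*\varphi_r$, $\hat F=F*\varphi$ and $K(x)=x/|x|^2$. By Newton's theorem, $G=\kappa*\log|\cdot|-\log|\cdot|$ is nonnegative and vanishes outside $B_1$. Away from the origin,
\[
\nabla G=-\zeta K,\qquad\Delta G=2\pi\kappa,\qquad\text{where }\zeta(x)=1-\int_{B_{|x|}}\kappa .
\]
The function $g-g*\kappa-G$ is constant. Hence
\begin{equation}\label{e:split}
b_i=(F*\kappa)(x_i)-\sum_{j\ne i}\nabla G(x_{ij}),\qquad
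\cH:=\frac1{4\pi}\int_\bT|\hat F|^2+\sum_{i<j}G(x_{ij})=H+\text{const}.
\end{equation}
Let $\rho_i=1\wedge\min_{j\ne i}|x_{ij}|$. The energy and the enlarged dissipation of a set $A$ are
\[
e(A)=\int_A(1+|\hat F|^2),\qquad D(A)=\sum_{x_i\in A}\left(|b_i|^2+\rho_i^{-2}\right).
\]
Testing $\varphi*\mu=1/\pi+\dv\hat F/(2\pi)$ against a cutoff gives
\begin{equation}\label{e:count}
\mu(B(z,r))\ls r^2+e(B(z,3r))^{1/2},\qquad r\ge1.
\end{equation}
Finally, let $\lambda_i=\sum_{j:\,0<|x_{ij}|\le1}(1+\log|x_{ij}|^{-1})$.

\begin{lemma}\label{l:pack}
For $k=3,4$, and with $A^+$ the closed $1$-neighborhood of $A$,
\begin{equation}\label{e:pack}
\sum_{i\ne j}\frac{\rho_i^2}{|x_{ij}|^k}\ls\rho_j^{2-k},\qquad\lambda_i^2\ls D(\{x_i\}^+),\qquad\sum_{x_i\in A}\lambda_i\ls D(A^+).
\end{equation}
If the indices range over any finite set of lifted particles and $a_j\in\bC$, then
\begin{equation}\label{e:CZ}
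\sum_i\rho_i^2\Big|\sum_{j\ne i}\frac1{x_{ij}^2}\Big|^2+\sum_i\Big|\sum_{j\ne i}\frac1{x_{ij}^2}\Big|\ls\sum_j\rho_j^{-2},\qquad
\sum_i\rho_i\Big|\sum_{j\ne i}\frac{a_j}{x_{ij}^2}\Big|\ls\sum_j\left(|a_j|^2+\rho_j^{-2}\right).
\end{equation}
\end{lemma}
\begin{proof}
The discs $\Delta_i=B(x_i,\rho_i/2)$ are disjoint. Comparison with an integral gives the first bound in \eqref{e:pack}, and also $\sum_{j:\,0<|x_{ij}|\le1}\rho_j^2(1+\log|x_{ij}|^{-1})^2\ls1$. The second bound follows from this by Cauchy--Schwarz, and the third by inserting $1\le\rho_i^2\rho_j^{-2}+\rho_j^2\rho_i^{-2}$.

The Beurling transform $\mathcal Bu=\text{p.v.}\,z^{-2}*u$ is bounded on $L^p(\bC)$ for $1<p<\infty$. It maps $\one_{\Delta_j}/|\Delta_j|$ to $(z-x_j)^{-2}\one_{\Delta_j^c}$. So for $u=\sum a_j\one_{\Delta_j}/|\Delta_j|$, the mean of $\mathcal Bu$ over $\Delta_i$ is $s_i=\sum_{j\ne i}a_jx_{ij}^{-2}$. By Jensen's inequality,
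\[
\sum_i\rho_i^2|s_i|^p\le C_p\sum_j|a_j|^p\rho_j^{2-2p}.
\]
Take $p=2$ and $a_j=1$ for the first bound in \eqref{e:CZ}. For the second take $p=4/3$, and use $\rho|s|\le\rho^2|s|^{4/3}+\rho^{-2}$ and $|a|^{4/3}\rho^{-2/3}\le|a|^2+\rho^{-2}$.
\end{proof}

For a function $u$ we write $u^*(y)=\sup_{B(y,1)}|u|$.

\begin{lemma}\label{l:linear}
For smooth $f$ and $s\le t$,
\begin{equation}\label{e:duhamel}
X_t(f)=e^{-2(t-s)}X_s(f)+\int_s^te^{-2(t-u)}S_u(f)\,\rd u+\int_s^te^{-2(t-u)}\rd M_u(f),
\end{equation}
where $M(f)$ is a martingale with bracket rate $\frac2\beta\sum_i|\nabla f(x_i)|^2$, and
\begin{equation}\label{e:S}
S(f)=-\frac12\iint_{x\ne y}(\nabla f(x)-\nabla f(y))\cdot\nabla g(x-y)\,\rd\nu\,\rd\nu+\frac1\beta X(\Delta f).
\end{equation}
Moreover,
\begin{equation}\label{e:Sbound}
|S(f)|\ls\int(\nabla^2f)^*(y)\,e(B(y,5))\,\rd y .
\end{equation}
\end{lemma}
\begin{proof}
It\^o's formula gives \eqref{e:duhamel} with $S(f)=\sum\nabla f(x_i)\cdot b_i+\beta^{-1}X(\Delta f)+2X(f)$. Since $\pi^{-1}\int\nabla f\cdot F=-2X(f)$, symmetrization gives \eqref{e:S}.

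We use $\approx$ for equality up to the right side of \eqref{e:Sbound}. Note that $\mu(B(y,1))^2\ls e(B(y,5))$ by \eqref{e:count}. In particular $X(\Delta f)\approx0$. Insert \eqref{e:split} for $b_i$. After symmetrization the terms with $\nabla G$ are $\approx0$, because $|x||\nabla G(x)|\le\one_{B_1}$. The remaining term is
\[
\sum_i\nabla f(x_i)\cdot(\hat F*\varphi)(x_i)\approx\int\nabla f\cdot\hat F\,(\varphi*\mu)=-2X(f*\varphi)+\frac1{2\pi}\int\nabla f\cdot\hat F\,\dv\hat F .
\]
We have $X(f*\varphi)\approx X(f)$ because $\varphi$ is even. The last integral is $\approx0$ because $\hat F\dv\hat F=\dv(\hat F\otimes\hat F-\frac12|\hat F|^2\mathrm{Id})$.
\end{proof}

\section{Local law and rigidity}\label{s:local}

\begin{theorem}\label{t:local}
For every $\beta>0$ there is $C_0\ge1$ such that the following holds with $t_N=C_0\log N$. For all initial data, $t\ge t_N$, $z\in\bT$, $1\le r\le L$ and $p<\infty$,
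\[
\|e_t(B(z,r))\|_p\le C_p\,r^2 .
\]
\end{theorem}

\begin{corollary}\label{c:rigid}
For all initial data, $t\ge2t_N$, $p<\infty$ and smooth $f$,
\begin{equation}\label{e:rigid}
\|X_t(f)\|_p\le C_p\left(\|(\nabla^2f)^*\|_{L^1(\bT)}+\|(\nabla f)^*\|_{L^2(\bT)}\right).
\end{equation}
In particular, for $\psi\in C_c^\infty(B_{1/2})$, $z\in\bT$ and $1\le r\le L/4$,
\[
\Big\|X_t\Big(\psi\Big(\frac{\cdot-z}r\Big)\Big)\Big\|_p\le C_{p},\qquad\|(m_t*\varphi_r)(z)\|_p\le\frac{C_p}r,\qquad\|\mu_t(B(z,r))-r^2\|_p\le C_p\,r .
\]
\end{corollary}

The bounds are uniform in the initial data, so they also hold for random initial data, and in particular under $\Pi$.

\begin{remark}\label{r:sharp}
The order $\log N$ is optimal. Let $N$ be a square. Start from the square lattice, with each point $x$ moved by $N^{1/4}\sin(2\pi\Re x/L)$ in the horizontal direction. Then $\varphi*\mu_0$ is obtained from $\rd x/\pi$ by moving mass a distance $O(N^{1/4})$ through bounded densities, so $\cH_0\ls N^{3/2}$. By \eqref{e:LH}, $\bE\cH_t\ls N^{3/2}$ for $t\le\log N$. For $f=\cos(2\pi\Re x/L)$ we have $|X_0(f)|\asymp N^{3/4}$, and Lemma \ref{l:linear} gives $\bE X_t(f)=e^{-2t}X_0(f)+O(N^{1/2})$. Since $X(f)^2\ls e(\bT)$, we get $\bE e_t(\bT)\ge cN^{19/18}$ for $t\le\frac19\log N$. At these times Theorem \ref{t:local} and Corollary \ref{c:rigid} fail. So does Theorem \ref{t:entropy}, by \eqref{e:free} and Lemma \ref{l:ent} below.
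\end{remark}

\subsection{The energy is controlled by the enlarged dissipation}

This subsection is deterministic. We work with the lifted configuration, and radii may exceed $L$.

\begin{lemma}\label{l:eps}
There are $\delta,c,r_*>0$ such that, if $r\ge r_*$, $e(B_r)\ge\delta r^4$ and $e(B_{20r})\le\delta(20r)^4$, then $D(B_{4r})\ge cr^4$.
\end{lemma}
\begin{proof}
Fix a small $\delta\le1$. Suppose that the two hypotheses on $e$ hold along a sequence with $r\to\infty$ and $D(B_{4r})=o(r^4)$. We show that $e(B_r)=o(r^4)$ along a subsequence, which is a contradiction.

\emph{Step 1: three powers of the Stieltjes transform.} By \eqref{e:count}, $\mu(B_{4r})\ls r^2$. Write
\[
P(z):=m(z)+\bar z=\sum_{x_j\in B_{4r}}\frac1{z-x_j}+a(z),
\]
with $a$ holomorphic in $B_{4r}$. On $B_{7r/2}$ we have $a=a*\varphi$, so the integral of $|a|$ over this disc is $O(r^3)$. Hence $|a|\ls r$ and $|a'|\ls1$ on $B_{3r}$. Near $x_j\in B_{3r}$, with $w=z-x_j$,
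\[
P=\frac1w+p_j+p_j'w+\cdots,\qquad p_j=\bar x_j+\bar b_j,\qquad p_j'=a'(x_j)-\sum_{x_i\in B_{4r},\,i\ne j}\frac1{x_{ij}^2}.
\]
We have $\sum|b_j|^2=o(r^4)$, and $\sum|p_j'|=o(r^4)$ by \eqref{e:CZ}. The principal parts of $P^2$ and $P^3$ at $x_j$ are
\[
\frac1{w^2}+\frac{2p_j}w\qquad\text{and}\qquad\frac1{w^3}+\frac{3p_j}{w^2}+\frac{3(p_j^2+p_j')}w .
\]
Put $\tilde P(z)=P(rz)/r$, $z_j=x_j/r$ and $\tilde\mu=r^{-2}\sum_{z_j\in B_3}\delta_{z_j}$. Then on $B_3$,
\begin{equation}\label{e:powers}
\tilde P^k=\frac1z*\sigma_k+u_k+a_k,\qquad k=1,2,3 .
\end{equation}
Here $a_k$ is holomorphic, the measure $\sigma_k-k\bar z^{k-1}\tilde\mu$ has total variation $o(1)$, and
\[
u_1=0,\qquad u_2=\sum_j\frac{r^{-4}}{(z-z_j)^2},\qquad u_3=\sum_j\left(\frac{r^{-6}}{(z-z_j)^3}+\frac{3r^{-5}p_j}{(z-z_j)^2}\right).
\]
There are $O(r^2)$ terms and $t\mapsto t^{3/5}$ is subadditive, so $\int_{B_3}|u_k|^{3/5}\to0$. Since $\tilde P$ is bounded in $L^{9/5}(B_3)$, the integrals $\int_{B_3}|a_k|^{3/5}$ are bounded. As $|a_k|^{3/5}$ is subharmonic, the $a_k$ form normal families.

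Convolution with $1/z$ maps bounded sets of measures on $B_3$ to precompact subsets of $L^1_{\rm loc}$. So along a subsequence $\tilde\mu\to\mu_\infty$ weakly, $\tilde P\to P_\infty$ in $L^1_{\rm loc}(B_3)$, and every term in \eqref{e:powers} converges almost everywhere. It follows that $P_\infty^3\in L^p_{\rm loc}$ for $p<2$, and that $\bar\partial(P_\infty^k)=\pi k\bar z^{k-1}\mu_\infty$ in $B_3$. Expanding the powers of $m_\infty=P_\infty-\bar z$, we obtain
\begin{equation}\label{e:dbar}
\bar\partial m_\infty=\pi\mu_\infty-1,\qquad\bar\partial(m_\infty^2)=-2m_\infty,\qquad\bar\partial(m_\infty^3)=-3m_\infty^2 .
\end{equation}

\emph{Step 2: the limit vanishes.} Since $m_\infty\in L^5_{\rm loc}$, the functions $m_\infty^2$ and $m_\infty^3$ lie in $W^{1,5/2}_{\rm loc}$ and are continuous. Hence $m_\infty$ is continuous. On the open set $\Omega=\{m_\infty\ne0\}$, the quotient rule for $m_\infty^3/m_\infty^2$ gives $\bar\partial m_\infty=-1$. As a limit of gradients, $\bar m_\infty=-\nabla h$ for a real $h\in C^1(B_3)$. We have shown that
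\[
\Delta h\le2\text{ in }B_3,\qquad\Delta h=2\text{ in }\Omega=\{\nabla h\ne0\},\qquad\int_{B_3}|\nabla h|^2\ls\delta ,
\]
where the last bound follows from weak lower semicontinuity.

Suppose that $z_0\in\Omega\cap B_{3/2}$. Every critical point of $h-|z-z_0|^2/4$ lies in $\Omega$, where this function is smooth with Laplacian one. So it has no local maximum, and
\[
\max_{\partial B(z_0,s)}h\ge h(z_0)+\frac1{16},\qquad\frac12\le s\le1 .
\]
On the other hand $h-|z-z_0|^2/2$ is superharmonic, so the mean of $h$ on $\partial B(z_0,1/4)$ is at most $h(z_0)+1/32$. The bound on $\int|\nabla h|^2$ shows that, for some $s\in[1/2,1]$, this maximum and this mean differ by $O(\sqrt\delta)$. That is impossible for small $\delta$. Thus $m_\infty=0$ on $B_{3/2}$.

\emph{Step 3: the energy does not concentrate.} Let $\tilde m=\tilde P-\bar z$. By \eqref{e:powers} with $k=2$, $|\tilde m|\le|u_2|^{1/2}+v$ with $v\ge0$ bounded in $L^3(B_2)$. By Step 2, $|\tilde m|\wedge v\to0$ in $L^2(B_{3/2})$. In the original units the term $|u_2|^{1/2}$ becomes $u(z)=|\sum_j(z-x_j)^{-2}|^{1/2}$, and
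\[
\int_{B_{2r}}u^{3/2}\le\sum_j\int_{B_{2r}}|z-x_j|^{-3/2}\ls r^{5/2}.
\]
By Young's inequality $\|u*\varphi\|_{L^2(B_r)}\ls r^{5/3}$. Hence $\|\hat F\|_{L^2(B_r)}=o(r^2)$.
\end{proof}

\begin{proposition}\label{p:PL}
There is $c>0$ such that, if $R$ is large and $e(B(z,2R))\le cR^4$, then
\[
e(B(z,R))\ls R^2+D(B(z,2R)).
\]
For every configuration, $e(\bT)\ls D(\bT)$.
\end{proposition}
\begin{proof}
Call $y\in B(z,R)$ good if $e(B(y,r_*))\le\delta r_*^4$. The good points are covered by $O(R^2)$ such discs, so they carry energy $O(R^2)$. For any other $y$, let $r(y)\ge r_*$ be the largest $r\le R/20$ with $e(B(y,r))\ge\delta r^4$. If $c$ is small then $r(y)\le R/400$. So Lemma \ref{l:eps} applies and gives $e(B(y,20r(y)))\ls D(B(y,4r(y)))$. The first claim follows from Vitali's covering lemma for the discs $B(y,4r(y))$. For the second, let $R\to\infty$ in the periodic lift, and use $D(\bT)\ge N$.
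\end{proof}

\subsection{A Lyapunov function}

We use a cutoff $\chi$, with $\chi_i=\chi(x_i)$, in one of two settings.

In the \emph{global setting}, $\chi=1$, $\ell=L/100$, $\sB=\bT$ and $\tilde b_i=b_i$.

In the \emph{local setting}, $R\le L/1000$ is large, $\ell=R^{3/4}$ and $\sB=B(z,100R)$. The cutoff $0\le\chi\le1$ is supported in $B(z,20R)$ and satisfies $|\nabla^k\chi|\ls R^{-k}$. We put
\[
\theta=\varphi-\varphi*\kappa_\ell,\quad\Lambda=\kappa-\theta*\theta,\quad U=F*\theta,\quad\tilde b_i=b_i-(F*\Lambda)(x_i),\quad\Gamma=\int_{B(z,25R)}|\hat F*\varphi_\ell|^2 .
\]
In this setting all estimates are asserted only for configurations with
\begin{equation}\label{e:hyp}
e(\sB)\le R^{9/4}.
\end{equation}
By \eqref{e:count}, discs of radius $1$ and $\ell$ centered in $B(z,30R)$ then contain $O(R^{9/8})$ and $O(\ell^2)$ particles respectively. We can write $\Lambda=\varphi*\varphi_\ell*\Lambda'$ with $|\Lambda'|\ls\ell^{-2}\one_{B_{3\ell}}$. Therefore
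\begin{equation}\label{e:btilde}
\sum_i\chi_i|b_i-\tilde b_i|^2\ls\Gamma .
\end{equation}

\begin{lemma}\label{l:energy}
In the local setting, let
\[
\cH_\chi=\frac1{4\pi}\int\chi|U|^2+\sum_{i<j}\chi_{ij}G(x_{ij}),\qquad\chi_{ij}=\chi\Big(\frac{x_i+x_j}2\Big).
\]
Then $|\nabla\cH_\chi|^2\ls R^2+\Gamma+D(\sB)$ and
\[
\cL\cH_\chi\le-\frac12\sum_i\chi_i|b_i|^2+C\left(R^2+\Gamma+R^{-1/8}D(\sB)\right).
\]
\end{lemma}
\begin{proof}
We have $U=k*\mu$, where $k=K*\theta$ is a gradient supported in $B_{2\ell}$, with $\dv k=2\pi\theta$ and $|\nabla k(x)|\ls(1+|x|)^{-2}$. The gradient in $x_i$ of the first term of $\cH_\chi$ is
\[
-\frac1{2\pi}\int\chi(y)\nabla k(y-x_i)U(y)\,\rd y .
\]
If $\chi(y)$ is replaced by $\chi_i$, this becomes $-\chi_i(F*\theta*\theta)(x_i)$, by two integrations by parts and because $U$ is a gradient. With \eqref{e:split} we get $\nabla_i\cH_\chi=-\chi_i\tilde b_i+\eps_i$, where $\eps_i=0$ outside $B(z,21R)$ and
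\[
|\eps_i|\ls R^{-1}\left(\sqrt{\log R}\,\|U\|_{L^2(B(x_i,2\ell))}+\lambda_i\right).
\]
By \eqref{e:hyp}, \eqref{e:pack} and the bounds on particle numbers,
\[
\sum_i|\eps_i|^2\ls R^{-2}\left(\ell^2e(\sB)\log R+R^{9/8}D(\sB)\right)\le R^{7/4}\log R+R^{-7/8}D(\sB).
\]
Hence $\sum|b_i||\eps_i|\ls R^2+R^{-1/8}D(\sB)$. Together with \eqref{e:btilde}, this bounds $|\nabla\cH_\chi|^2$ and $b\cdot\nabla\cH_\chi$ as required.

For the Laplacian, note that $\sum_i\Delta_{x_i}U=\nabla\dv U$ and $\dv U=2\pi\theta*\mu$. So
\begin{align*}
\Delta\cH_\chi={}&\frac1{2\pi}\sum_i\int\chi|\nabla k(\cdot-x_i)|^2-\int(\theta*\mu)\,\nabla\chi\cdot U+O\left(R^{-2}D(\sB)\right)\\
&-2\pi\int\chi(\theta*\mu)^2+2\pi\sum_{i\ne j}\chi_{ij}\kappa(x_{ij}).
\end{align*}
The first term is $O(R^2)$ and the second is $O(e(\sB)/R)$. On the support of $\chi$ we have $\theta*\mu=\varphi*\mu+O(1)$, so $(\theta*\mu)^2\ge(\varphi*\mu)^2-C\varphi*\mu$. Also $\int\chi(\varphi*\mu)^2\ge\sum_{i\ne j}\chi_{ij}\kappa(x_{ij})-Ce(\sB)/R$. Thus the second line is at most $CR^2$.
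\end{proof}

The next lemma supplies the term $\sum\rho_i^{-2}$. It expresses that the noise does not allow the force on $x_i$ to stay much smaller than $1/\rho_i$.

\begin{lemma}\label{l:Phi}
In both settings there is a smooth function $\Phi$ of the configuration such that $0\le\Phi\le2\sum\chi_i$, $|\nabla\Phi|^2\ls D(\sB)$, and
\[
\cL\Phi\le-\sum_i\chi_i\rho_i^{-2}+C\sum_i\chi_i\left(1+|b_i|^2+|\tilde b_i|^2\right)+CR^{-1/4}D(\sB).
\]
The last term is absent in the global setting.
\end{lemma}
\begin{proof}
Let $0\le\omega\le1$ be smooth, equal to one on $B_1$ and supported in $B_2$. For a small $\eps$ define
\begin{gather*}
w_i=\Big(1+\sum_{j\ne i}\frac{\omega(x_{ij}/\ell)}{|x_{ij}|^4}\Big)^{1/4}\ge\rho_i^{-1},\qquad y_i=\frac{\tilde b_i}{w_i},\\
\vartheta(y)=\omega(2y)\left(2-\sqrt{\eps^2+|y|^2}\right),\qquad\Phi=\sum_i\chi_i\vartheta(y_i).
\end{gather*}
The function $\vartheta$ is supported in $B_1$. Uniformly in $\eps$, we have $|\nabla\vartheta|\le C$ and $\nabla^2\vartheta\le C-c\eps^{-1}\one_{B_\eps}$ as quadratic forms.

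Tile $\bT$ by squares $Q$ of side between $\ell/2$ and $\ell$, and consider one that meets the support of $\chi$. Let $Q^+$ be its $100\ell$-neighborhood in $\bT$, lifted to the fundamental square with the same center. It contains $O(\ell^2)$ particles. Below $x_i\in Q$ and $x_j\in Q^+$, and $\Sigma_Q=\sum_j\rho_j^{-2}$. We have $\tilde b_i=\sum_{j\ne i}k(x_{ij})$, where $k=-\nabla g$ in the global setting and $k=K-K*\Lambda$ in the local one. In both cases the derivatives of order $n=1,2$ of $k(x)-1/\bar x$ are $O(\ell^{-1-n})$ at the points $x_{ij}$.

We claim the following bounds, where $\nabla$ and $\Delta$ act in all variables and $a\in\bC^N$ is arbitrary:
\begin{gather}
|\nabla w_i|\ls w_i^2,\qquad|\Delta w_i|\ls w_i^3,\qquad|\Delta\tilde b_i|\ls1,\qquad|\nabla\tilde b_i|^2\ge cw_i^4-C,\label{e:P1}\\
\sum_i\Big(w_i^2+\frac{|\nabla\tilde b_i|^2}{w_i^2}\Big)\ls\Sigma_Q,\qquad\sum_i\frac{|a\cdot\nabla\tilde b_i|+|a\cdot\nabla w_i|}{w_i}\ls\Sigma_Q+\sum_j|a_j|^2.\label{e:P2}
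\end{gather}
Indeed, $1+\sum_{j\ne i}|x_{ij}|^{-4}\asymp w_i^4$ and $|x_{ij}|^{-1}\le w_i$. These facts and the harmonicity of $1/\bar x$ give \eqref{e:P1}. Next, $w_i^2\le\rho_i^{-2}+\rho_i^2w_i^4$, so $\sum w_i^2\ls\Sigma_Q$ by \eqref{e:pack} with $k=4$. Furthermore,
\begin{gather*}
|\nabla\tilde b_i|^2\ls w_i^4+\Big|\sum_{j\ne i}\frac1{x_{ij}^2}\Big|^2,\qquad
|a\cdot\nabla\tilde b_i|\ls\Big|\sum_{j\ne i}\frac{a_i-a_j}{x_{ij}^2}\Big|+|a_i|+\ell^{-2}\sum_j|a_j|,\\
\frac{|a\cdot\nabla w_i|}{w_i}\ls|a_i|w_i+\sum_{j\ne i}\frac{|a_j|}{w_i^4|x_{ij}|^5}\le|a_i|w_i+\sum_{j\ne i}\frac{|a_j|\rho_i^2}{|x_{ij}|^3}.
\end{gather*}
So \eqref{e:P2} follows from $w_i^{-1}\le\rho_i$, from \eqref{e:CZ}, and from \eqref{e:pack} with $k=3$.

When $|y_i|\le1$, the quotient rule and \eqref{e:P1} give
\[
|\nabla y_i|^2+|\Delta y_i|\ls w_i^2+\frac{|\nabla\tilde b_i|^2}{w_i^2},\qquad|a\cdot\nabla y_i|\le\frac{|a\cdot\nabla\tilde b_i|+|a\cdot\nabla w_i|}{w_i}.
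\]
When $|y_i|\le\eps$ they also give $|\nabla y_i|^2\ge cw_i^2-C$. When $|y_i|>\eps$ we have $w_i^2<\eps^{-2}|\tilde b_i|^2$. In all cases, therefore,
\[
\one_{|y_i|\le\eps}|\nabla y_i|^2\ge c\rho_i^{-2}-C-C\eps^{-2}|\tilde b_i|^2 .
\]
Now apply the chain rule, use \eqref{e:P2} with $a=b$, and sum over $Q$. The sets $Q^+$ have bounded overlap. In the local setting $\chi$ oscillates by $O(R^{-1/4})$ on each of them, and the terms in which $\chi$ is differentiated contribute $O(D(\sB)/R)$. We obtain
\[
\cL\Phi\le(C-c\eps^{-1})\sum_i\chi_i\rho_i^{-2}+C_\eps\sum_i\chi_i\left(1+|b_i|^2+|\tilde b_i|^2\right)+CR^{-1/4}D(\sB),
\]
and we fix $\eps$ so that $C-c\eps^{-1}\le-1$. Finally, \eqref{e:P2} gives $|a\cdot\nabla\Phi|\le C(D(\sB)+|a|^2)$ for every $a$. The choice $a=\nabla\Phi/(2C)$ bounds $|\nabla\Phi|^2$.
\end{proof}

Fix a small constant $c_1>0$. In the global setting let $Y=\cH+c_1\Phi$ and $D=D(\bT)$. By \eqref{e:LH} and Lemma \ref{l:Phi},
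\begin{equation}\label{e:Yglobal}
\cL Y\le-cD+CN,\qquad|\nabla Y|^2\ls D,\qquad Y+N^{-6}Y^2\ls D .
\end{equation}
In the last bound, $Y\ls D$ comes from Proposition \ref{p:PL} and \eqref{e:pack}. The quadratic term comes from the crude estimate $Y\ls N^3+N^2\max\rho_i^{-1}$.

In the local setting let $Y^\chi=\cH_\chi+c_1\Phi\ge0$. Under \eqref{e:hyp},
\begin{equation}\label{e:Ylocal}
\begin{gathered}
\cL Y^\chi\le-c\sum_i\chi_i\left(|b_i|^2+\rho_i^{-2}\right)+C\left(R^2+\Gamma+R^{-1/8}D(\sB)\right),\\
|\nabla Y^\chi|^2\ls R^2+\Gamma+D(\sB).
\end{gathered}
\end{equation}
Recall that $U=\hat F-\hat F*\kappa_\ell$. So if $\chi=1$ on $B(z,R)$ and $\chi=0$ outside $B(z,R'-R)$, then
\begin{equation}\label{e:compare}
e(B(z,R))\ls Y^\chi+\Gamma+R^2,\qquad Y^\chi\ls e(B(z,R'))+D(B(z,R')).
\end{equation}

\subsection{Proof of Theorem \ref{t:local}}

We begin with the largest scale.

\begin{proposition}\label{p:global}
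There is $t_*\ls\log N$ such that, for all initial data and all $s\ge t_*$, the random variable
\[
\sup_{s\le u\le s+1}\cH_u+\int_s^{s+1}D_u(\bT)\,\rd u
\]
has expectation $O(N)$, and is $O(N)$ with probability at least $1-Ce^{-cN}$.
\end{proposition}
\begin{proof}
By \eqref{e:Yglobal}, $\cL e^{\alpha Y}\le\alpha e^{\alpha Y}(CN-cD)$ for a small constant $\alpha>0$. Let $y(t)=C_1(N+N^6e^{-c_2t}/t)$. Considering $t\le1/c_2$ and $t>1/c_2$ separately, we see that $-y'\le2c_2y+6y^2/(C_1N^6)$. We have
\[
(\partial_t+\cL)e^{\alpha(Y-y)}\le\alpha e^{\alpha(Y-y)}\left(CN-c(Y+N^{-6}Y^2)-y'\right).
\]
If $c_2$ is small and $C_1$ is large, the right side is negative when $Y\ge y/2$. Otherwise it is at most $Cy^2e^{-\alpha y/2}\le C$. Since $y(0+)=\infty$, we get $\bE e^{\alpha(Y_\tau-y(\tau))}\le Ct$ for all stopping times $0<\tau\le t$.

Let $t_*=6c_2^{-1}\log N$, so that $y\le2C_1N$ after time $t_*$. By the Markov property at time $s-t_*$,
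\[
\bP\Big(\sup_{s\le u\le s+1}Y_u\ge2C_1N+v\Big)\ls e^{-\alpha v}\log N,\qquad v\ge0 .
\]
The claims about $D$ follow because $\exp\alpha\big(Y_u+c\int_s^uD-CN(u-s)\big)$ is a supermartingale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
By covering, it suffices to treat $r=1$. We choose a large constant $\sT$ and then a large constant $R_*$. Until they are fixed, implicit constants do not depend on them. Let $r_k=100^{-k}L/10$, and let $k_*$ be the last index with $r_k\ge R_*$. Put
\[
s_k=t-2\sT(k_*+1-k),\qquad I_k=[s_k,t].
\]
Then $|I_k|\ls\sT\log r_k$. We take $C_0$ so large that $s_0\ge t_*$.

Let $\Omega_0$ be the event that the bound of Proposition \ref{p:global} holds on all unit intervals in $I_0$. Then $\bP(\Omega_0^c)\le C_\sT e^{-cN}$. Let $\Omega_k$ be the part of $\Omega_{k-1}$ on which
\begin{equation}\label{e:induct}
e_s(B(z,r_k))\le\sT^2r_k^2\quad(s\in I_k),\qquad\int_s^{s+1}D_u(B(z,r_k))\,\rd u\le\sT^2r_k^2\quad([s,s+1]\subset I_k).
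\end{equation}
For $k=0$ these bounds hold on $\Omega_0$. We will prove that, for every $p$,
\begin{equation}\label{e:step}
\bP(\Omega_k\setminus\Omega_{k+1})\le C_{p,\sT}\,r_k^{-p},\qquad0\le k<k_* .
\end{equation}
This implies the theorem, since $e_t(B(z,1))$ is at most $\sT^2r_k^2$ on $\Omega_k$ and is always $O(N^2)$. We use the local setting with $R=r_{k+1}$. On $\Omega_k$, condition \eqref{e:hyp} holds throughout $I_k$.

\emph{Step 1: the field at large scales.} We show that, on $\Omega_k$ and outside an event of probability $C_{p,\sT}R^{-p}$,
\begin{equation}\label{e:Gamma}
\Gamma_s\ls R^2\qquad\text{for all }s\in I':=[s_k+\sT,t].
\end{equation}
Let $a_j=r_{j+1}$ for $j<k$, and $a_k=\ell$. For $y\in B(z,25R)$,
\[
(\hat F*\varphi_\ell)(y)=(\hat F*\varphi_{r_0})(y)+\sum_{j=0}^kX(f_{j,y}),\qquad f_{j,y}=\big(K*\varphi*(\varphi_{a_j}-\varphi_{r_j})\big)(y-\cdot).
\]
The first term is $O(1)$ on $\Omega_0$. The function $f_{j,y}$ is supported in $B(z,0.8r_j)$, with $|\nabla f_{j,y}|\ls r_j^{-3/2}$ and $|\nabla^2f_{j,y}|\ls r_j^{-9/4}$.

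Apply \eqref{e:duhamel} to $f_{j,y}$ from time $s_j$ to time $s$, and measure each term by its root mean square over $y\in B(z,25R)$. By \eqref{e:induct}, the initial term is $O(\sT e^{-2(s-s_j)})$. Here we use Cauchy--Schwarz for $j<k$ and Young's inequality for $j=k$. By \eqref{e:Sbound}, the second term is $O(\sT^2r_j^{-1/4})$. Since $s-s_j\ge\sT+2\sT(k-j)$, the sum of these bounds over $j$ is $O(1)$.

On $\Omega_k$ the disc $B(z,0.8r_j)$ contains at most $Cr_j^2$ particles during $I_j$. Stop $M(f_{j,y})$ when this first fails, so that its bracket rate is $O(1/r_j)$. Integration by parts bounds the stochastic integral in \eqref{e:duhamel} by $2\sup_{I_j}|M-M_{s_j}|$. By the Burkholder--Davis--Gundy inequality, this has $L^p$ norm $O_p((|I_j|/r_j)^{1/2})$. By Minkowski's inequality, the sum over $j$ of the root mean squares has $L^p$ norm $O_p((\sT R^{-1}\log R)^{1/2})$ for $p\ge2$. Markov's inequality proves \eqref{e:Gamma}.

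\emph{Step 2: improvement of the energy.} Let $\chi'$ be a cutoff equal to one on $B(z,10R)$. Let $\chi''$ be equal to one on $B(z,R)$ and supported in $B(z,2R)$. For either cutoff, by \eqref{e:Ylocal}, \eqref{e:induct} and \eqref{e:Gamma}, the martingale part of $Y^\chi$ has bracket $O(\sT^2R^2|I_k|)$ over $I'$. Its oscillation is thus at most $R^2$, outside an event of probability $2\exp(-cR^2/(\sT^2|I_k|))$. On the remaining event, for all $u\le v$ in $I'$,
\begin{equation}\label{e:integrated}
Y_v^\chi+c\int_u^v\sum_i\chi_i\left(|b_i|^2+\rho_i^{-2}\right)\le Y_u^\chi+CR^2(1+v-u).
\end{equation}
Let $s\in I_{k+1}$, so that $s-\sT\in I'$. By \eqref{e:induct} and \eqref{e:compare}, there is $u\in[s-\sT,s-\sT+1]$ with $Y_u^{\chi'}\ls\sT^2R^2$. By \eqref{e:integrated} on $[u,s]$, there is $u'\in[u,s]$ with $D_{u'}(B(z,10R))\ls\sT R^2$. Proposition \ref{p:PL} gives $e_{u'}(B(z,5R))\ls\sT R^2$, and so $Y_{u'}^{\chi''}\ls\sT R^2$.

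Now apply \eqref{e:integrated} with $\chi''$, starting from $u'$, and use \eqref{e:compare}. Both quantities in \eqref{e:induct}, with $k+1$ in place of $k$, are at most $C\sT R^2$. Since $C$ does not depend on $\sT$, we may take $\sT\ge C$. This proves \eqref{e:step}.
\end{proof}

\subsection{Proof of Corollary \ref{c:rigid}}

Use \eqref{e:duhamel} with $s=t-t_N$. The initial term is $O(N^{-2}\cdot NL\sup|\nabla f|)$, which is bounded by the right side of \eqref{e:rigid}. For $u\ge t_N$, Theorem \ref{t:local}, \eqref{e:Sbound} and \eqref{e:count} give
\begin{equation}\label{e:Sp}
\|S_u(f)\|_p\le C_p\|(\nabla^2f)^*\|_{L^1},\qquad\Big\|\sum_i|\nabla f(x_i(u))|^2\Big\|_p\le C_p\|(\nabla f)^*\|_{L^2}^2 .
\end{equation}
Now \eqref{e:rigid} follows from the Burkholder--Davis--Gundy inequality. For the Stieltjes transform, take $f=(\nabla g*\varphi_r)(z-\cdot)$. For the particle number, bound $\one_{B(z,r)}$ above and below by $\one_{B(z,r\pm1)}*\varphi$. \qed

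\section{Equilibrium on the microscopic scale}\label{s:entropy}

Let $P_t$ be the law of the unlabelled configuration at time $t$, and let $\KL$ denote relative entropy.

\begin{theorem}\label{t:entropy}
For every $\beta>0$,
\[
\lim_{N\to\infty}\ \sup_{x(0)}\ \sup_{t\ge3t_N}\ \frac1N\KL(P_t\,|\,\Pi)=0 .
\]
\end{theorem}

By the entropy inequality, an event of probability at most $e^{-cN}$ under $\Pi$ has probability $o(1)$ at any time $t\ge3t_N$. Thus every property of the spatially averaged microscopic statistics that is enforced by a large deviation bound at speed $N$, such as those in \cite{LS1}, passes from equilibrium to the dynamics.

\subsection{Entropy production}

For a law $Q$ of configurations in a region, $\Ent(Q)\ge0$ denotes its entropy relative to the Poisson process of intensity $1/\pi$ in that region. On $N$-point configurations, $\Pi$ has density $e^{-\beta\cH}/Z$ with respect to this process, and $Z\le1$. For a law $Q$ of such configurations,
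\begin{equation}\label{e:free}
\KL(Q|\Pi)=\Ent(Q)+\beta\bE_Q\cH+\log Z,\qquad-\log Z=\Ent(\Pi)+\beta\bE_\Pi\cH .
\end{equation}

\begin{lemma}\label{l:ent}
For $t\ge2t_N$, we have $\Ent(P_t)+\bE\cH_t+\KL(P_t|\Pi)\ls N$. Also $\Ent(\Pi)+\bE_\Pi\cH\ls N$.
\end{lemma}
\begin{proof}
By Proposition \ref{p:global}, \eqref{e:free} and the stationarity of $\Pi$, it suffices to bound $\Ent(P_t)$. By convexity we may condition on $x(t-1)$. By Girsanov's theorem, the expected entropy of the path on $[t-1,t]$, relative to the motion without drift, is at most $\frac\beta4\bE\int_{t-1}^t\sum|b_i|^2\ls N$. Let $p$ be the time one heat kernel of that motion. Its density at $\{y_j\}$ with respect to the Poisson process is $(e\pi)^N$ times the permanent of $p(x_i(t-1)-y_j)$. A permanent of nonnegative entries is at most the product of its column sums. So
\[
\Ent(P_t)\le CN+\bE\sum_{i,j}p(x_i(t-1)-x_j(t))\ls N,
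\]
by Theorem \ref{t:local} and \eqref{e:count}.
\end{proof}

Let $\bar P_t$ be the average of $P_t$ over all translations of $\bT$. It is the law of \eqref{DBM} with randomly translated initial data, and it has a smooth positive density away from collisions. Write $I(Q)=\int|\nabla\log(\rd Q/\rd\Pi)|^2\rd Q$. We use the entropy dissipation inequality for reversible diffusions \cite[Chapter 5]{BGL},
\begin{equation}\label{e:diss}
\KL(\bar P_t|\Pi)+\frac1\beta\int_s^tI(\bar P_u)\,\rd u\le\KL(\bar P_s|\Pi).
\end{equation}
Consider a sequence of laws $P=\bar P_t$, with $N\to\infty$, arbitrary initial data and $t\ge2t_N$. We call it \emph{slow} if
\[
I(P)=o(N)\qquad\text{and}\qquad\sup_NN^{-1}\bE_PD(\bT)<\infty .
\]
Fix an open ellipse $\cE$ centered at $0$. The configuration outside $\cE$ determines the number $n$ of particles inside. Let $p$ and $p_*$ be the conditional densities of these particles on $\cE^n$ under $P$ and $\Pi$, and let $h_\cE=\int p\log(p/p_*)$.

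\begin{lemma}\label{l:gibbs}
Along a slow sequence, $\bE_Ph_\cE\to0$.
\end{lemma}
\begin{proof}
In this proof constants depend on $\cE$ and on the sequence. Let $J=\int|\nabla\log(p/p_*)|^2p$ and $d=\int D(\cE)p$. By translation invariance, $\bE J=|\cE|L^{-2}I(P)\to0$ and $\bE d\ls1$. Since $\nabla_i\log p_*=\beta b_i$,
\begin{equation}\label{e:fisher}
\int|\nabla\sqrt p|^2\ls J+d .
\end{equation}
Let $V=\sum_{x_j\notin\cE}(g*\kappa)(\cdot-x_j)$ and $\Xi=1+\mu(\cE^+)+\sup_\cE|\nabla V|$. Then $\Xi$ depends only on the outside configuration. On $\cE$ we have $\nabla V=-F*\kappa+O(n)$, so all moments of $\Xi$ are bounded by Theorem \ref{t:local}. We can write $p_*\propto e^{-\beta(V_0+V_1)}$, where $V_1\ge0$ is the sum of $G(x_{ij})$ over the pairs with a point in $\cE$, and $|V_0|+|\nabla V_0|\ls\Xi^2$.

We first show that $h_\cE\to0$ in probability. It suffices to consider a sequence of outside configurations with $\Xi$ and $d$ bounded and $J\to0$. Along a subsequence, $n$ is constant, the outside particles in $\cE^+$ converge, and $V_0$ converges uniformly. Then $\log p_*$ converges in $L^q(\cE^n)$ for all $q<\infty$. It also converges locally uniformly on the connected open set $O$ of tuples of distinct points. By \eqref{e:fisher} and Rellich's theorem, we may assume that $p$ converges in $L^q(\cE^n)$ for some $q>1$. Since $J\to0$, the gradient of $\sqrt{p/p_*}$ tends to zero in $L^2_{\rm loc}(O)$. So $p$ and $p_*$ have the same limit, and $h_\cE\to0$.

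It remains to prove uniform integrability. For every $\delta>0$,
\[
\int p\log p\le\delta\int|\nabla\sqrt p|^2+C_\delta n .
\]
For $n=1$ this follows from $\int p\log p\le\log\int p^2$ and Sobolev's inequality, and such inequalities tensorize. Also $-\log p_*\le\beta V_1+C\Xi^2$, and $V_1\ls\Xi\sum_{x_i\in\cE}\rho_i^{-1}\le\delta D(\cE)+C_\delta\Xi^3$. Thus $0\le h_\cE\le C\delta(J+d)+C_\delta\Xi^3$ for every $\delta$, which suffices.
\end{proof}

\subsection{Changing the configuration in an ellipse}

For $1\le a\le L$, an \emph{$a$-bump} is a function supported in a disc of radius $O(a)$ whose derivatives of order $k$ are $O_k(a^{-k})$. By Corollary \ref{c:rigid}, $\|X(f)\|_2\ls1$ for every bump, under $P_t$ or $\bar P_t$ with $t\ge2t_N$, and under $\Pi$.

A kernel $k(x,y)$ has \emph{type $(a,a')$} if it is supported in a product of discs of radii $O(a)$ and $O(a')$, and $\nabla_x^i\nabla_y^jk=O_{i,j}(a^{-i}a'^{-j})$. Expand such a kernel in a Fourier series on a larger product of squares, or on the torus, and multiply by cutoffs. This writes it as a rapidly convergent sum of products $f(x)f'(y)$ of an $a$-bump and an $a'$-bump. Our bounds for bumps involve only finitely many derivatives. So for random signed measures $\sigma,\sigma'$, Cauchy--Schwarz gives
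\begin{equation}\label{e:bilinear}
\Big\|\iint k\,\rd\sigma\,\rd\sigma'\Big\|_1\ls vv'\qquad\text{if }\|\sigma(f)\|_2\ls v\text{ and }\|\sigma'(f')\|_2\ls v'\text{ for these bumps.}
\end{equation}

Write $g=\text{const}+\sum_ag_a$, where $a$ runs over the powers of two up to order $L$. Here $g_1=G$, $g_a=G(\cdot/a)-G(2\cdot/a)$, and the last term is the smooth remainder. For $a\ge2$, $g_a$ is an $a$-bump. From now on $\ell$ is a fixed power of two. Then
\begin{equation}\label{e:dyadic}
H=\text{const}+H^\ell+\sum_{a>\ell}H_a,\qquad H^\ell=\sum_{i<j}G(x_{ij}/\ell),\qquad H_a=\frac12\iint g_a(x-y)\,\rd\nu\,\rd\nu .
\end{equation}
A partition of unity and \eqref{e:bilinear} give $\|H_a\|_1\ls L^2/a^2$.

Let $\cE=R\cE_0$ for a fixed ellipse $\cE_0$, with $\ell\ll R\ll L$, and let $\sw=R^{1/10}$. We call a random signed measure $\sigma$ \emph{tame} if every $a$-bump $f$ satisfies
\[
\|\sigma(f)\|_2\ls\begin{cases}1&\text{if }\dist(\operatorname{supp}f,\partial\cE)>\sw,\\ a&\text{always},\\ R^{3/5}&\text{if }a\ge R^{3/4}.\end{cases}
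\]

\begin{lemma}\label{l:cut}
Let $x$ have law $\Pi$, or $\bar P_t$ with $t\ge2t_N$.
\begin{enumerate}
\item The measures $\one_\cE\nu$ and $\one_{\cE^c}\nu$ are tame. For them the first bound holds whenever $\operatorname{supp}f$ avoids $\partial\cE$, and the third holds with $R^{1/2}$.
\item Let $x'$ be a random $N$-point configuration that agrees with $x$ outside $\cE$, and suppose that $\one_\cE\nu'$ is tame. Then
\[
\sum_{a>\ell}\|H_a(x')-H_a(x)\|_1\ls R^2\ell^{-2}+R^{7/4}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to treat $\one_\cE\nu$. The first bound is Corollary \ref{c:rigid}. For the second, apply \eqref{e:rigid} to $f\cdot(\one_\cE*\varphi)$, which differs from $f\one_\cE$ on $O(a)$ unit discs.

For the third, translation invariance gives $\|X(f)\|_2^2=\sum_k|\hat f(k)|^2s(k)$, where $s\ge0$ is a function on the dual lattice with $s(0)=0$. Take $f=\varphi(v\,\cdot)$. Then $\|X(f)\|_2^2\ls1$ for $2\pi/L\le v\le1$. For $v>1$ we have $\|X(f)\|_2^2\ls v^{-2}\bE\mu(B_2)^2$, by averaging over translations. Hence
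\[
\sum_{|k|\le v}s(k)\ls v^4\wedge v^2,\qquad\sum_{k\ne0}|k|^{-3}s(k)\ls1 .
\]
The Fourier transform of an ellipse satisfies $|\widehat{\one_\cE}(k)|^2\ls R^4\wedge R|k|^{-3}$. Splitting the sum at $|k|=2|\xi|$, we get $\|X(e^{\ri\xi\cdot x}\one_\cE)\|_2\ls R^2|\xi|^2+R^{1/2}$. The Fourier series $\sum c_\xi e^{\ri\xi\cdot x}$ of an $a$-bump has $\sum|c_\xi|(1+a^2|\xi|^2)\ls1$. So $\|X(f\one_\cE)\|_2\ls R^2/a^2+R^{1/2}$.

(2) We have $H_a(x')-H_a(x)=\frac12\iint g_a\,\rd(\nu'-\nu)\,\rd(\nu'+\nu)$. Both measures are tame, and the first is supported in $\bar\cE$ and has mass zero.

For $a\le R$, use a partition of unity at scale $a$ and \eqref{e:bilinear}. There are $O(R^2/a^2)$ pieces away from $\partial\cE$, each contributing $O(1)$. The other pieces number $O(R(a+\sw)/a^2)$. Each of them contributes $O(a^2)$ if $a<R^{3/4}$ and $O(R^{6/5})$ otherwise.

For $a>R$, replace $g_a(x-y)$ by $g_a(x-y)-g_a(-y)$ and cut off in $x$. The result is $R/a$ times a kernel of type $(R,a)$, and it contributes $O(R^{11/5}/a)$. Summing over $a$ gives the claim.
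\end{proof}

\subsection{Proof of Theorem \ref{t:entropy}}

\begin{proposition}\label{p:var}
Along a slow sequence, $\KL(P|\Pi)=o(N)$.
\end{proposition}
\begin{proof}
We use Shearer's inequality \cite{MT}. It states that, if each coordinate belongs to at most $k$ sets of a family, then the entropies of the marginals on these sets, relative to a product measure, sum to at most $k$ times the total relative entropy. Apply it to the translates of a union of cells of a fine grid, and approximate from outside. For a translation invariant law $Q$, and $A$ a disc or its complement, this gives
\begin{equation}\label{e:shearer}
\Ent(Q|_A)\le|A|L^{-2}\Ent(Q).
\end{equation}

Take $\cE=B_R$, $B'=B_{R-\sw}$, $A=\cE\setminus B'$ and $n_0=R^2-R\sw$. Let $\Pi'$ be $\Pi|_{B'}$ conditioned on $\mu(B')\le n_0$. By Corollary \ref{c:rigid}, the probabilities $\Pi(\mu(B')>n_0)$ and $P(n<n_0)$ are smaller than any power of $R$.

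Given $x$ with law $P$, we define $x'$ by replacing the $n$ particles in $\cE$. If $n\ge n_0$, we put an independent sample of $\Pi'$ in $B'$, and place the remaining $k$ particles independently and uniformly in $A$. If $n<n_0$, we place all $n$ independently and uniformly in $\cE$. The second case is so unlikely that it contributes $O_\ell(R^{-1})$ to each estimate below.

The measure $\one_\cE\nu'$ is tame. For its part in $B'$ this follows from Lemma \ref{l:cut}(1), which also gives $\|k-|A|/\pi\|_2\ls R^{1/2}$. For its part in $A$, computing the mean and variance given $k$ shows that $\|\int_Af\,\rd\nu'\|_2^2\ls R\sw\wedge a^2$ for every $a$-bump.

Let $q$ be the conditional law of the new particles given the outside configuration. Since $\KL(q|p_*)\ge0$ and $\KL(p|p_*)=h_\cE$, the chain rule gives
\begin{equation}\label{e:var}
\Ent(P)-\Ent(P|_{\cE^c})-\bE\Ent(q)+\beta\bE[H(x)-H(x')]\le\bE h_\cE .
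\end{equation}
By \eqref{e:shearer}, the first two terms together are at least $|\cE|L^{-2}\Ent(P)$. The particles in $A$ contribute at most $|A|+k\log k$ to $\Ent(q)$. The conditioning increases $\Ent(\Pi|_{B'})\ls R^2$ by at most $O(1)$. So
\[
\bE\Ent(q)\le|\cE|L^{-2}\Ent(\Pi)+CR\sw\log R .
\]

Next we compare $H^\ell$, whose expectation under $P$ and $\Pi$ is $O_\ell(N)$. Pairs outside $\cE$ cancel. By translation invariance, the remaining pairs of $x$ contribute at least $|B_{R-\ell}|L^{-2}\bE_PH^\ell$ in expectation. The pairs of $x'$ within $B'$ contribute at most $|\cE|L^{-2}\bE_\Pi H^\ell+O_\ell(1)$. Those with a point in $A$ contribute $O_\ell(R\sw)$, because that point is uniform and $G$ is integrable. No other pairs interact, since $\sw>\ell$. Combining this with \eqref{e:dyadic} and Lemma \ref{l:cut}(2),
\[
\bE[H(x)-H(x')]\ge|\cE|L^{-2}(\bE_PH-\bE_\Pi H)-CR^2\ell^{-2}-C_\ell R^{7/4}.
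\]
By \eqref{e:free} and \eqref{e:var}, $|\cE|L^{-2}\KL(P|\Pi)\le\bE h_\cE+CR^2\ell^{-2}+C_\ell R^{7/4}$. Divide by $R^2$. Let $N\to\infty$ using Lemma \ref{l:gibbs}, then let $R\to\infty$, and then $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:entropy}]
Take any sequence of initial data. By Lemma \ref{l:ent}, \eqref{e:diss} and Proposition \ref{p:global}, there is $s\in[2t_N,3t_N]$ with $I(\bar P_s)\ls N/t_N$ and $\bE D_s(\bT)\ls N$. This gives a slow sequence. By Proposition \ref{p:var} and \eqref{e:diss},
\begin{equation}\label{e:small}
\sup_{t\ge3t_N}\KL(\bar P_t|\Pi)+\int_{3t_N}^\infty I(\bar P_u)\,\rd u=o(N).
\end{equation}
It remains to remove the average over translations. Let $\bar W=N^{-1}\sum W_i$. The process $(x_i-\sqrt{2/\beta}\,\bar W)_i$ is a function of $(W_i-\bar W)_i$, so it is independent of $\bar W$. For $t\ge1$, the law of $\sqrt{2/\beta}\,\bar W(t)$ on $\bT$ is at most $CN^2$ times the uniform law. Hence $P_t\le CN^2\bar P_t$. As $\rd\bar P_t/\rd\Pi$ is translation invariant,
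\[
\KL(P_t|\Pi)=\KL(P_t|\bar P_t)+\KL(\bar P_t|\Pi)\le C\log N+o(N).\qedhere
\]
\end{proof}

\section{Central limit theorem}\label{s:clt}

For a real test function $\psi$, let
\[
\sigma_\psi^2=\frac1{2\pi\beta}\int|\nabla\psi|^2 .
\]

\begin{theorem}\label{t:clt}
Let $\beta>0$. Take any sequence of initial data and any times $t\ge4t_N$, and let $N\to\infty$.
\begin{enumerate}
\item If $\psi$ is smooth on $\bC/\bZ^2$ and $f=\psi(\cdot/L)$, then $X_t(f)$ converges in law to $\mathcal N(0,\sigma_\psi^2)$.
\item Let $\psi\in C_c^\infty(B_{1/2})$, let $r\le L$ tend to infinity at any rate, and let $f_z=\psi((\cdot-z)/r)$. Then for every real $\xi$,
\[
\frac1{L^2}\int_\bT\left|\bE e^{\ri\xi X_t(f_z)}-e^{-\xi^2\sigma_\psi^2/2}\right|\rd z\to0 .
\]
\end{enumerate}
\end{theorem}

In \eqref{e:duhamel} the term $S(f)$ is a priori of the same order as the martingale. We will see that it is an average of the microscopic shear stress
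\[
T_i=\sum_{j\ne i}\zeta(x_{ij}/\ell)\,\frac{x_{ij}}{\bar x_{ij}} .
\]

\subsection{Vanishing of the shear stress}

For $\gamma\in\{1,\ri\}$ let $\mathsf Jz=\ri z+\gamma\bar z/2$. This real linear map has trace zero and $\mathsf J^2=-3/4$. So the maps $A_s=e^{s\mathsf J}$ preserve area and preserve an ellipse $\cE_0$. Let $\cE=R\cE_0$ and
\[
\Theta_\gamma(z)=\frac1{|\cE|}\sum_{x_i\in z+\cE}\Re(\bar\gamma T_i).
\]

\begin{proposition}\label{p:stress}
Along a slow sequence, $\limsup_{R\to\infty}\limsup_{N\to\infty}\bE_P|\Theta_\gamma(0)|\ls1/\ell$.
\end{proposition}
\begin{proof}
Let $\tau_s$ apply $A_s$ to the particles in $\cE$ and fix the others. It preserves Lebesgue measure on $\cE^n$. So $\Psi=\beta\max_\pm(H(x)-H(\tau_{\pm s}x))$ satisfies $\int e^\Psi p_*\le2$. The entropy inequality gives
\begin{equation}\label{e:Psi}
\bE\Psi\le\bE h_\cE+\log2 .
\end{equation}
We now expand $H(\tau_sx)-H(x)$ for $|s|\le1$, with all errors in $L^1(P)$. The image of $\one_\cE\nu$ under $A_s$ is tame. By Lemma \ref{l:cut}, the scales $a>\ell$ contribute $O(R^2\ell^{-2}+R^{7/4})$.

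In $H^\ell$, consider a pair with $x_i\in\cE$ and $x_j\notin\cE$. Both before and after the change, its energy is $O_\ell(1+\log_+(1/\dist(x_j,\partial\cE)))$. Since $P$ has constant intensity and the local particle numbers have bounded moments, these pairs contribute $O_\ell(R)$.

For the pairs inside $\cE$, Taylor's formula gives
\[
G(A_sx/\ell)-G(x/\ell)=-\frac s2\,\zeta(x/\ell)\Re(\bar\gamma x/\bar x)+s^2k_s(x).
\]
Here $k_s$ is supported in $B_{C\ell}$ and $|\nabla^jk_s(x)|\le C_j|x|^{-j}$, uniformly in $s$ and $\ell$. Also $\int k_s=0$, because $A_s$ preserves area. Therefore
\[
\sum_{x_i,x_j\in\cE,\ i\ne j}k_s(x_{ij})=\iint_{x\ne y}(\one_\cE*\varphi_\ell)(x)\,k_s(x-y)\,\rd\nu\,\rd\nu+O_\ell(R).
\]
Decompose $k_s$ dyadically. Distances $O(1)$ contribute $O(R^2)$ by the local law. Distances of order $a$ contribute $O(R^2/a^2)$ by \eqref{e:bilinear}. Altogether,
\[
H(\tau_sx)-H(x)=-\frac s4|\cE|\,\Theta_\gamma(0)+O\left(s^2R^2+\ell^{-2}R^2\right)+O_\ell(R^{7/4}).
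\]
Insert this in \eqref{e:Psi} with $s=1/\ell$, and use Lemma \ref{l:gibbs}.
\end{proof}

\subsection{Proof of Theorem \ref{t:clt}}

Let $f$ be one of the test functions in the theorem, with $r=L$ in the first case. We estimate \eqref{e:S} at a time $u\ge3t_N$, with errors in $L^1(P_u)$. We have $X(\Delta f)=O(r^{-2})$. By \eqref{e:bilinear}, $g_a$ contributes $O(a^{-2})$ for $\ell<a\le r$, and $O(1/(ra))$ for $a>r$. The scales $a\le\ell$ together give the kernel
\[
\frac12\zeta\Big(\frac{x-y}\ell\Big)(\nabla f(x)-\nabla f(y))\cdot K(x-y)=\zeta\Big(\frac{x-y}\ell\Big)\left[\frac{\Delta f(x)}4+\Re\Big(\partial^2f(x)\frac{x-y}{\bar x-\bar y}\Big)+O_\ell(r^{-3})\right],
\]
where $\partial$ is the complex derivative. In the first term, restoring the diagonal costs $X(\Delta f)/4$, and then \eqref{e:bilinear} gives the bound $O(\ell^{-2})$. In the second term the parts involving $\rd x/\pi$ are $O_\ell(1/r)$, because $x/\bar x$ has mean zero on circles. Thus
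\[
S(f)=\sum_i\Re\left(\partial^2f(x_i)T_i\right)+O(\ell^{-2})+O_\ell(1/r).
\]
Split $T_i$ into its real and imaginary parts, and replace the coefficient of each by its average over the corresponding ellipse centered at $x_i$. If $f$ is centered at $z$, this gives
\[
\bE|S_u(f)|\ls\frac1{r^2}\sum_\gamma\int_{B(z,2r)}\bE_{P_u}|\Theta_\gamma(y)|\,\rd y+\ell^{-2}+\frac{C_{\ell,R}}r .
\]
Let $\mathsf s(u)$ be the left side in the first case of the theorem, and its average over $z$ in the second. In both cases
\[
\mathsf s(u)\ls\sum_\gamma\bE_{\bar P_u}|\Theta_\gamma(0)|+\ell^{-2}+C_{\ell,R}/r .
\]
By Proposition \ref{p:stress}, $\mathsf s(u)\to0$ along every slow sequence. So for all $\eps>0$ there is $\delta>0$ such that, for large $N$, we have $\mathsf s(u)\le\eps$ whenever $I(\bar P_u)\le\delta N$ and $\bE D_u(\bT)\le N/\eps$.

By \eqref{e:small}, the first condition fails on a set of times $u\ge3t_N$ of measure $o(1)$. By Proposition \ref{p:global}, the second fails on a set of measure $O(\eps)$ in each unit interval. Since $\mathsf s(u)\ls1$ by \eqref{e:Sp}, we conclude that
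\[
\int_{3t_N}^te^{-2(t-u)}\mathsf s(u)\,\rd u\to0 .
\]
Now use \eqref{e:duhamel} with $s=3t_N$. The initial term is $O(1/N)$, and we have just shown that the second term is negligible. The stochastic integral has bracket
\[
\frac2\beta\int_{3t_N}^te^{-4(t-u)}\Big(\frac1\pi\int|\nabla f|^2+X_u(|\nabla f|^2)\Big)\rd u=\sigma_\psi^2+O(r^{-2})
\]
in $L^1$, uniformly in $z$, by Corollary \ref{c:rigid}. The martingale central limit theorem completes the proof. \qed

\end{document}
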